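\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cE}{\mathcal{E}}

\title{Failure of real density for rational points on elliptic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over $\Q$ with Zariski-dense rational points and connected real locus. We show that $X(\Q)$ need not be dense in $X(\R)$, already when $\dim X=3$. Thus Mazur's conjecture, as corrected by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer, fails for threefolds. The recent Diophantine definitions of $\Z$ in $\Q$ imply that it fails in some unspecified dimension. Our example is explicit and independent of that work, and the construction extends to every number field with a real place. It rests on two functions on the square of a rank one elliptic curve which have a common real zero but take coprime values at every rational point.
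\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Conjecture and main result}
Let $K$ be a number field with a fixed embedding $K\subset\R$, and let $X$ be a smooth integral variety over $K$. The real locus $X(\R)$ is a manifold with finitely many connected components, and one may ask for the closure of $X(K)$ inside it. For $K=\Q$, Mazur \cite[Conjecture 1]{Maz92} predicted that this closure is a union of components whenever $X(\Q)$ is Zariski-dense. Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CTSSD97} found a surface for which this fails, on a component whose rational points are not Zariski-dense. They proposed the following correction.

\begin{conjecture}[{\cite[Conjecture 4]{CTSSD97}, stated there for $K=\Q$}]\label{conj:main}
Let $U$ be a connected component of $X(\R)$. If $X(K)\cap U$ is Zariski-dense in $X$, then it is dense in $U$ for the real topology.
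\end{conjecture}

This is true for curves. Preprints from November 2026 imply that it is false in some dimension, as we explain in \S\ref{subsec:related}. Our main result is that it fails in dimension three.

\begin{theorem}\label{thm:main}
Let $n\geq 3$.
\begin{enumerate}
\item There is a smooth projective geometrically integral variety $X$ of dimension $n$ over $\Q$ such that $X(\R)$ is connected, $X(\Q)$ is Zariski-dense in $X$, and $X(\Q)$ is not dense in $X(\R)$.
\item Let $K\subset \R$ be a number field over which there is an elliptic curve of rank one. Then Conjecture~\ref{conj:main} fails for some smooth projective geometrically integral variety of dimension $n$ over $K$.
\end{enumerate}
\end{theorem}

Koymans--Pagano \cite{KP25} and Zywina \cite{Zyw25} have shown that every number field carries an elliptic curve of rank exactly one. So (2) applies to every number field with a real place. The only dimension that we leave open is two.

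Over $\Q$ we can write down equations and determine the closure exactly.

\begin{theorem}\label{thm:explicit}
Let $V\subset \A^6_\Q$, with coordinates $(\xi,s,t,\zeta,w_1,w_2)$, be defined by
\begin{equation}\label{eq:V}
\begin{aligned}
\zeta^2&=1+\xi(\xi-1)(\xi-5)(s^2+t^2),\\
w_1^2&=2(\xi s)^4-4(\xi s)^2+3,\\
w_2^2&=3(\xi t)^4-16(\xi t)^2+32.
\end{aligned}
\end{equation}
Then $V$ is a smooth geometrically integral threefold. The manifold $V(\R)$ has four connected components, and $\xi$ takes every real value on each of them. The closure of $V(\Q)$ in $V(\R)$ is the set $\{\xi\geq 0\}$.
\end{theorem}

Our threefolds are families of elliptic curves over an abelian surface. Rational points are plentiful because translations of infinite order, in the base and in the fibers, spread a single point over an open subset of the real locus. To confine them we use an elliptic version of a familiar fact: for $m$ odd, the integers $a^m-1$ and $a^{m'}+1$ have no common odd prime factor. On a curve $E$ of rank one, the corresponding statement gives functions $f,g$ on $E\times E$ whose values at rational points are coprime. Nevertheless $f$ and $g$ have a common real zero. Coprimality and Hilbert reciprocity force a function $\xi$ to be positive at all rational points, while over the common zero $\xi$ changes sign within one component.

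In the threefolds of Theorem~\ref{thm:main}, the base and every smooth fiber satisfy Conjecture~\ref{conj:main}. The same method gives a counterexample which is a family of geometrically rational surfaces over an abelian surface; see Theorem~\ref{thm:chatelet}.

\subsection{Motivation and related work}\label{subsec:related}
Mazur's questions were prompted in part by Hilbert's tenth problem. By Noetherian induction, Conjecture~\ref{conj:main} for varieties of dimension at most $n$ implies that the real closure of the rational points of any variety of dimension at most $n$ has finitely many components. In particular the full conjecture is incompatible with a Diophantine definition of $\Z$ in $\Q$.

Following OpenAI's negative solution of Hilbert's tenth problem over $\Q$ \cite{OAI26}, such definitions were announced in \cite{ZQ26} and by Bhargava--Burungale \cite{BB26}. The consequence for Mazur's conjecture is recorded by Kozachinskiy--Pasten--Vidaux \cite{KPV26}. An extension to all number fields is given in \cite{HTP26}; for fields that are not totally real it uses an announced proof of the $abc$ conjecture. These works already refute Conjecture~\ref{conj:main} in unrestricted dimension, and we claim no priority for that. Sun's definition of $\Z$ with $26$ unknowns \cite{Sun26} shows that some counterexample has dimension at most $26$, but the induction does not identify it. We know of no earlier counterexample of dimension three, and of no earlier one given by explicit equations. None of these preprints is used below. Our varieties say nothing about Diophantine definability, since the closure in Theorem~\ref{thm:explicit} is semi-algebraic.

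Most positive results concern surfaces or abelian varieties. For diagonal quartics and Kummer surfaces see Logan--McKinnon--van Luijk \cite{LMvL10} and Gvirtz-Chen \cite{GC19}. For abelian varieties, and for the question over real number fields, see Waldschmidt's survey \cite{Wal04}.

Several ingredients of our construction have a history. The divisibility properties of multiples of a point on an elliptic curve go back to Ward \cite{War48}. Poonen \cite{Poo03} used them, for curves of rank one, to disprove the analogue of Mazur's conjecture over large subrings of $\Q$. Excluding a real component by reciprocity is an idea of Swinnerton-Dyer \cite{SD62}, and the fibers in Theorem~\ref{thm:chatelet} are close to Iskovskikh's surface \cite{Isk71}. An obstruction of this kind that comes from an unramified Brauer class is constant on real components. Ours comes from a class that is ramified along a divisor which no rational point meets modulo a relevant prime. Scarcity of rational points on a base has been used to get beyond the Brauer--Manin obstruction by Poonen \cite{Poo10}, Harpaz--Skorobogatov \cite{HS14} and Colliot-Th\'el\`ene--P\'al--Skorobogatov \cite{CTPS16}. Berg--Nakahara \cite{BN22} did so over elliptic curves of positive rank.

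\section{Notation}

Throughout we adopt these conventions.
\begin{itemize}
\item $K\subset\R$ is a number field. Real points and inequalities refer to the given embedding.
\item For a prime $\p$ of $K$, we write $v_\p$ for the normalized valuation, $K_\p$ for the completion and $k_\p$ for the residue field.
\item $(a,b)_v$ is the quadratic Hilbert symbol at a place $v$. Hilbert reciprocity states that $\prod_v(a,b)_v=1$ for $a,b\in K^\times$.
\item $G=4^{\Z}(1+4\Z_2)$. This subgroup of $\Q_2^\times$ contains the squares, and $(-1,a)_2=1$ for $a\in G$.
\item For an elliptic curve $E$, the origin is $O$ and the identity component of $E(\R)$ is the circle $E(\R)^0$. An infinite subgroup of $E(\R)$ is dense in each component that it meets.
\end{itemize}
We also use the following standard facts about a smooth integral variety $W$ over $\R$. The real points of a proper closed subvariety are nowhere dense in $W(\R)$, so a nonempty open subset of $W(\R)$ is Zariski-dense. If the subvariety has codimension at least two, removing it disconnects no connected open subset of $W(\R)$.

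\section{A family of elliptic curves}\label{sec:family}

Fix $e\in K$ with $e>0$ and $e\neq1$, and put
\[
\varphi(\xi)=\frac{(\xi-1)(\xi-e)}{\xi}=\xi+\frac{e}{\xi}-1-e .
\]
In this section we study the cubics
\[
\cE_q:\quad \eta^2=\xi^2+q\,\xi(\xi-1)(\xi-e)=\xi\bigl(q\xi^2+(1-(1+e)q)\xi+eq\bigr).
\]
The cubic $\cE_q$ is an elliptic curve, with origin at infinity, unless $q=0$ or $(1-(1+e)q)^2=4eq^2$. It contains the points $(0,0)$ and $(1,1)$. Where $\xi\neq0$ we set $\zeta=\eta/\xi$, and the equation becomes
\begin{equation}\label{eq:fiber}
\zeta^2=1+q\,\varphi(\xi).
\end{equation}

\subsection{Density in the fibers}

\begin{lemma}\label{lem:infinite-order}
There is a finite set $\Sigma\subset K$ such that, for $q\in K\setminus\Sigma$, the curve $\cE_q$ is elliptic and $(1,1)$ has infinite order on it.
\end{lemma}
\begin{proof}
Substitute $q=r^{-2}$ and $\eta'=r\eta$. The family becomes
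\[
\eta'^2=r^2\xi^2+\xi(\xi-1)(\xi-e),
\]
which has good reduction at $r=0$, and our section becomes $(1,r)$. It does not have order two, but it specializes at $r=0$ to a point of order two. In residue characteristic zero, specialization is injective on torsion. So the section has infinite order.

In the coordinates $(q\xi,q\eta)$ the family $\cE_q$ degenerates at $q=0$ to a nodal cubic, so it is not isotrivial. By Silverman's specialization theorem \cite[Theorem C]{Sil83}, a non-torsion section of such a family has torsion specialization at only finitely many $q\in K$.
\end{proof}

\begin{lemma}\label{lem:fiber-density}
Let $q\in K\setminus\Sigma$ with $q>0$. Every point of $\cE_q(\R)$ with $\xi>0$ lies in the closure of $\cE_q(K)$.
\end{lemma}
\begin{proof}
The two nonzero roots of the cubic in $\xi$ have product $e>0$. If they are non-real or both negative, the points with $\xi\geq0$ lie on the identity component. If both are positive, $\cE_q(\R)$ has two components, containing $O$ and $(0,0)$ respectively. In each case a point with $\xi>0$ lies on a component that meets $\cE_q(K)$. This group is infinite by Lemma~\ref{lem:infinite-order}.
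\end{proof}

\subsection{Local conditions on $\xi$}

\begin{lemma}\label{lem:local}
Let $\p$ be a prime of $K$ at which $e$ is a unit. Suppose that $q,\xi\in K_\p^\times$ and $\zeta\in K_\p$ satisfy \eqref{eq:fiber}.
\begin{enumerate}
\item If $v_\p(q)$ is even and $v_\p(q)\leq0$, then $v_\p(\xi)$ is even.
\item If $\p\nmid2$, $e\equiv1\pmod\p$, and $q$ is a square with $v_\p(q)<0$, then $\xi$ is a square in $K_\p$.
\item If $K_\p=\Q_2$, $e=5$ and $q\in1+4\Z_2$, then $\xi\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The substitution $\xi\mapsto e/\xi$ preserves $\varphi$. It also preserves each conclusion, because $e$ is a unit in (1), a square in (2), and an element of $G$ in (3). So we may assume $v_\p(\xi)\geq0$. We use the equation in the form
\begin{equation}\label{eq:cleared}
\xi\zeta^2=\xi+q(\xi-1)(\xi-e).
\end{equation}

(1) If $v_\p(\xi)>0$, the right side of \eqref{eq:cleared} has valuation $v_\p(q)$, which is even.

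(2) If $\xi\equiv1\pmod\p$, then $\xi$ is a square by Hensel's lemma. Otherwise $(\xi-1)(\xi-e)$ is a unit congruent to $(\xi-1)^2$, hence a square. The right side of \eqref{eq:cleared} is $q(\xi-1)(\xi-e)$ times a unit congruent to $1$, so it is a nonzero square.

(3) Suppose $\xi\equiv3\pmod4$. Then $\xi-1$ and $\xi-5$ both have valuation one, and \eqref{eq:fiber} gives $\zeta^2\equiv5\pmod8$, which is impossible. This settles the case where $\xi$ is a unit. If $v_2(\xi)>0$, the right side of \eqref{eq:cleared} is a unit. Then $v_2(\xi)$ is even, so $4\mid\xi$, and $\xi\zeta^2\equiv5q\equiv1\pmod4$. Hence $\xi\in G$.
\end{proof}

\subsection{A criterion for failure of density}
Let $B$ be a smooth geometrically integral surface over $K$, and let $q$ be a nonconstant regular function on $B$. Let $B^\circ\subset B$ be the open set of points $b$ for which $\cE_{q(b)}$ is elliptic. Define
\[
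X^\circ(B,q)=\{(b,\xi,\zeta)\in B^\circ\times\mathbb{G}_m\times\A^1 : \zeta^2=1+q(b)\varphi(\xi)\}.
\]
This is a smooth geometrically integral threefold, which we abbreviate to $X^\circ$.

\begin{proposition}\label{prop:positive}
Let $\Omega\subset B(\R)$ be an open set on which $q\geq0$ and in which $B(K)\cap\Omega$ is dense. Every point of $X^\circ(\R)$ that lies over $\Omega$ and has $\xi>0$ is in the closure of $X^\circ(K)$.
\end{proposition}
\begin{proof}
Let $(b,\xi,\zeta)$ be such a point. After a small move within its fiber we may assume $\zeta\neq0$. The set $q^{-1}(\Sigma)$ is nowhere dense, so there are points $b_j\in B(K)\cap\Omega$ converging to $b$ with $q(b_j)\notin\Sigma$. For large $j$ they lift to real points $(b_j,\xi,\zeta_j)$ converging to $(b,\xi,\zeta)$. Each of these is a limit of $K$-points of its own fiber, by Lemma~\ref{lem:fiber-density}.
\end{proof}

\begin{lemma}\label{lem:one-component}
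Let $\psi:W\dashrightarrow X$ be a rational map over $\R$, with $W$ smooth and integral and $X$ projective. If $\Omega'\subset W(\R)$ is open and connected, then $\psi$ sends all the points of $\Omega'$ at which it is defined into a single component of $X(\R)$.
\end{lemma}
\begin{proof}
The indeterminacy locus has codimension at least two, so its complement in $\Omega'$ is connected.
\end{proof}

The next proposition reduces our task to the construction of a suitable function $q$.

\begin{proposition}\label{prop:criterion}
In the situation of Proposition~\ref{prop:positive}, assume moreover that
\begin{enumerate}
\item $q$ vanishes at some point $z\in\Omega$, and
\item $\xi>0$ at every point of $X^\circ(K)$.
\end{enumerate}
Let $X$ be a smooth projective variety containing $X^\circ$ as a dense open subset. Then $X(\R)$ has a component $U$ such that $X(K)\cap U$ is Zariski-dense in $X$ but not dense in $U$.
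\end{proposition}
\begin{proof}
Choose an affine neighborhood $B'\subset B_\R$ of $z$ on which the maximal ideal of $z$ is generated by two functions $\tau_1,\tau_2$. Since $q\geq0$ near $z$, it vanishes there to order at least two. So
\[
q=a_1\tau_1^2+a_2\tau_1\tau_2+a_3\tau_2^2
\]
with $a_1,a_2,a_3$ regular on $B'$. Define $W\subset B'\times\A^4$ by
\[
\tau_1=\xi s,\qquad \tau_2=\xi t,\qquad \zeta^2=1+\xi(\xi-1)(\xi-e)(a_1s^2+a_2st+a_3t^2).
\]
Where $\xi\neq0$, the first two equations determine $s$ and $t$, and the third is \eqref{eq:fiber}. Thus the part of $W$ where $\xi\neq0$ and $b\in B^\circ$ is an open subset of $X^\circ_\R$.

Consider the real point of $W$ over $z$ with $\xi=s=t=0$ and $\zeta=1$. There the Jacobian of the three equations with respect to $(\tau_1,\tau_2,\zeta)$ is invertible. So $W$ is smooth at this point, and $(\xi,s,t)$ are local analytic coordinates. Replace $W$ by a smooth integral Zariski neighborhood of the point; it is birational to $X_\R$. Let $\Omega'$ be a small ball in the coordinates $(\xi,s,t)$, lying over $\Omega$.

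By Lemma~\ref{lem:one-component}, the set $\Omega'\cap X^\circ(\R)$ lies in one component $U$ of $X(\R)$. It is dense in $\Omega'$, so its parts $\{\xi>0\}$ and $\{\xi<0\}$ are nonempty open subsets of $U$. The first lies in the closure of $X(K)$ by Proposition~\ref{prop:positive}, so $X(K)\cap U$ is Zariski-dense. The second contains no $K$-point, by (2).
\end{proof}

\section{Construction of coprime functions}\label{sec:coprime}

We now produce the functions $f$ and $g$. We first do so for one curve over $\Q$, where the formulas are simple, and then for an arbitrary curve of rank one.

\subsection{An explicit curve}\label{subsec:explicit-curve}
Let $E_0/\Q$ be the elliptic curve
\[
y^2=x^3-4x^2+6x .
\]
The cubic has only one real root, so $E_0(\R)$ is connected and $x\geq0$ on it.

We recall descent by two-isogeny \cite[Chapter 3]{ST15}. For a curve $y^2=x^3+ax^2+bx$ with $a,b\in\Z$, there is a homomorphism $\delta$ from its group of rational points to $\Q^\times/\Q^{\times2}$. It sends $(0,0)$ to $b$ and every other affine point to its $x$-coordinate. Its image consists of classes of squarefree divisors $c$ of $b$, and if $c$ occurs then
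\[
w^2=cm^4+am^2n^2+(b/c)n^4
\]
has an integer solution with $m,n$ coprime. If $\delta'$ is the same map for $y^2=x^3-2ax^2+(a^2-4b)x$, then the rank $r$ satisfies $2^{r+2}=|\operatorname{im}\delta|\cdot|\operatorname{im}\delta'|$.

\begin{lemma}\label{lem:rank}
The group $E_0(\Q)$ has rank one.
\end{lemma}
\begin{proof}
Since $x\geq0$, the image of $\delta$ lies in $\{1,2,3,6\}$. The points $(2,2)$ and $(3,3)$ show that it is this whole group.

The isogenous curve is $y^2=x^3+8x^2-8x$, so the image of $\delta'$ lies in $\{\pm1,\pm2\}$ and contains $-2$. If it contained $2$, we could solve $w^2=2m^4+8m^2n^2-4n^4$ with $m,n$ coprime. For $m$ odd this gives $w^2\equiv2\pmod4$. For $m$ even it gives $(w/2)^2\equiv-1\pmod8$. Both are impossible. Hence $|\operatorname{im}\delta'|=2$ and $r=1$.
\end{proof}

Put $F_1(f)=2f^4-4f^2+3$ and $F_2(g)=3g^4-16g^2+32$. Both quartics are separable and positive on $\R$. Consider the smooth affine curves
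\[
C_1:\ w_1^2=F_1(f),\qquad C_2:\ w_2^2=F_2(g).
\]
Their smooth completions $\overline{C}_1,\overline{C}_2$ have genus one and contain the rational points $(1,1)$ and $(2,4)$ respectively. The formulas
\begin{equation}\label{eq:maps}
(f,w_1)\mapsto\Bigl(\frac{3}{f^2},\frac{3w_1}{f^3}\Bigr),\qquad
(g,w_2)\mapsto\Bigl(\frac{8}{g^2},\frac{4w_2}{g^3}\Bigr)
\end{equation}
define nonconstant maps to $E_0$. So each $\overline{C}_i$ is an elliptic curve isogenous to $E_0$ over $\Q$, and $C_i(\Q)$ is infinite. The real locus $C_i(\R)$ consists of two connected sheets, $w_i>0$ and $w_i<0$, which are exchanged by $w_i\mapsto-w_i$. Both sheets therefore contain rational points, and $C_i(\Q)$ is dense in $C_i(\R)$.

\begin{proposition}\label{prop:coprime-explicit}
Let $(f,w_1)\in C_1(\Q)$ and $(g,w_2)\in C_2(\Q)$, and put $q=f^2+g^2$. Then $q\in1+4\Z_2$, and $v_p(q)$ is even and at most $0$ for every prime $p\equiv3\pmod4$.
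\end{proposition}
\begin{proof}
If $v_2(f)>0$ then $F_1(f)\equiv3\pmod4$, and if $v_2(f)<0$ then $F_1(f)$ has odd valuation. So $f$ is a $2$-adic unit. If $v_2(g)\leq0$ then $F_2(g)/g^4\equiv3\pmod4$. So $g\in2\Z_2$, and $q\in1+4\Z_2$.

Let $p\equiv3\pmod4$. Then $v_p(q)=2\min(v_p(f),v_p(g))$, so we must show that $v_p(f)$ and $v_p(g)$ are not both positive. Note that $f,g\neq0$, because $3$ and $32$ are not squares. The set
\[
H=\{P\in E_0(\Q): v_p(x(P))<0\}\cup\{O\}
\]
is a subgroup of $E_0(\Q)$, and it is torsion-free by the Nagell--Lutz theorem \cite[Chapter 2]{ST15}. By Lemma~\ref{lem:rank} it is cyclic, so $\delta(H)$ has order at most two. If $v_p(f)$ and $v_p(g)$ were both positive, both points in \eqref{eq:maps} would lie in $H$. Their images under $\delta$ are $3$ and $2$, a contradiction.
\end{proof}

\subsection{Arbitrary curves of rank one}\label{subsec:general-curve}
Let $E$ be an elliptic curve of rank one over $K$, given by $y^2=x^3+a_4x+a_6$ with $a_4,a_6\in\mathcal{O}_K$. Let $S$ be the set of primes dividing $2(4a_4^3+27a_6^2)$.

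Let $N$ be a positive even multiple of the order of the torsion subgroup of $E(K)$. Then $N\cdot E(K)$ is infinite cyclic. Let $R$ be a generator, and define rational functions on $E\times E$ by
\begin{equation}\label{eq:fg}
f(P,Q)=\frac{1}{x(2NP+R)},\qquad g(P,Q)=y(NQ).
\end{equation}
Let $B\subset E\times E$ be the open set on which both are regular.

\begin{proposition}\label{prop:coprime-general}
The functions $f$ and $g$ have a common zero in $B(\R)\cap(E(\R)^0\times E(\R)^0)$. On the other hand, for every $b\in B(K)$ and every prime $\p\notin S$,
\[
\min\bigl(v_\p(f(b)),\,v_\p(g(b))\bigr)\leq0 .
\]
\end{proposition}
\begin{proof}
Since $N$ is even, $R$ lies in the circle $E(\R)^0$. This group is divisible and has a point $T$ of order two. So it contains points $P,Q$ with $2NP+R=O$ and $NQ=T$. The pair $(P,Q)$ is a common zero of $f$ and $g$.

Now let $b=(P,Q)\in B(K)$, and let $\overline{R}\in E(k_\p)$ be the reduction of $R$. If $v_\p(f(b))>0$, then $2NP+R$ reduces to $O$. This point is an odd multiple of $R$, so $\overline{R}$ has odd order. If $v_\p(g(b))>0$, then $NQ$ reduces to a point of order two. This point is a multiple of $R$, so $\overline{R}$ has even order. The two cases exclude each other.
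\end{proof}

\begin{remark}
The two halves of the proposition express a difference between the real place and the finite ones. In the circle, the odd multiples of $R$ accumulate at $O$, and the multiples of $R$ accumulate at the point of order two. In a finite cyclic group at most one of these two coincidences can occur.
\end{remark}

\section{The explicit threefold}\label{sec:explicit}

In this section $K=\Q$ and $e=5$. The functions $f=\xi s$ and $g=\xi t$ define a morphism $V\to C_1\times C_2$. With $q=f^2+g^2$, the open set $\{\xi\neq0\}$ of $V$ is the hypersurface \eqref{eq:fiber} in $C_1\times C_2\times\mathbb{G}_m\times\A^1$. In particular it contains $X^\circ(C_1\times C_2,q)$ as a dense open subset.

\subsection{Geometry and real points}

\begin{lemma}\label{lem:smooth}
The variety $V$ is smooth and geometrically integral.
\end{lemma}
\begin{proof}
The projection $(\xi,s,t):V\to\A^3$ is finite and flat. It is \'etale along $\xi=0$, where $\zeta,w_1,w_2$ are nonzero. Hence $\{\xi\neq0\}$ is dense in $V$, and it suffices to prove that this open set is smooth. Geometric integrality then follows from that of $X^\circ(C_1\times C_2,q)$.

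At a singular point of \eqref{eq:fiber} we would have $\zeta=0$, $q\varphi(\xi)=-1$, $\varphi'(\xi)=0$ and $dq=0$. The middle two conditions give $\xi=\pm\sqrt5$ and $q=(3\pm\sqrt5)/8$, so $q$ is real and nonzero. The last condition says that $f^2$ is critical on $C_1$ and $g^2$ is critical on $C_2$. Thus $fw_1=gw_2=0$, that is,
\[
f^2\in\Bigl\{0,\ 1\pm\tfrac{i\sqrt2}{2}\Bigr\},\qquad g^2\in\Bigl\{0,\ \tfrac{8\pm4i\sqrt2}{3}\Bigr\}.
\]
The sum of two such numbers is either zero or non-real. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:components}
The components of $V(\R)$ are the four sets on which $w_1$ and $w_2$ have given signs. On each of them $\xi$ takes all real values, and each contains a point with $\xi=\zeta=1$.
\end{lemma}
\begin{proof}
Since $F_1$ and $F_2$ are positive on $\R$, each of the four sets is open and is homeomorphic to the hypersurface $M\subset\R^4$ defined by the first equation in \eqref{eq:V}. Start at any point of $M$, and scale $(s,t)$ down to $(0,0)$ with $\xi$ fixed. The right side of the equation moves monotonically to $1$, so the path lifts to $M$. It ends on one of the two lines $\{s=t=0,\ \zeta=\pm1\}$. There are points of $M$ with $\zeta=0$, for instance with $\xi=-1$, and these are joined to both lines. So $M$ is connected. The line with $\zeta=1$ gives the remaining assertions.
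\end{proof}

\subsection{Rational points}

\begin{proposition}\label{prop:sign}
Every point of $V(\Q)$ has $\xi>0$.
\end{proposition}
\begin{proof}
We have $\xi\neq0$, since otherwise $w_1^2=3$. So \eqref{eq:fiber} holds, with $q$ as in Proposition~\ref{prop:coprime-explicit}. By Lemma~\ref{lem:local}(3) we have $(-1,\xi)_2=1$. For $p\equiv3\pmod4$, Lemma~\ref{lem:local}(1) shows that $v_p(\xi)$ is even, so $(-1,\xi)_p=1$. For $p\equiv1\pmod4$ the symbol is trivial because $-1$ is a square in $\Q_p$. Hilbert reciprocity now gives $(-1,\xi)_\infty=1$, which means $\xi>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
By Lemmas~\ref{lem:smooth} and~\ref{lem:components}, only the closure of $V(\Q)$ remains to be determined. It is contained in $\{\xi\geq0\}$ by Proposition~\ref{prop:sign}.

Apply Proposition~\ref{prop:positive} with $B=C_1\times C_2$ and $\Omega=B(\R)$. It shows that the closure contains $X^\circ(\R)\cap\{\xi>0\}$. This set is dense in $\{\xi>0\}$, because $X^\circ$ is a dense Zariski-open subset of the smooth variety $V$. Finally $\{\xi>0\}$ is dense in $\{\xi\geq0\}$, because $\xi$ is a local coordinate along $\xi=0$.
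\end{proof}

\section{Families of rational surfaces}\label{sec:chatelet}

Proposition~\ref{prop:coprime-explicit} can also be combined with Ch\^atelet surfaces in place of elliptic curves. Put $\theta=r^2-3$, and let $Y\subset\A^7_\Q$, with coordinates $(r,s,t,\zeta_1,\zeta_2,w_1,w_2)$, be defined by
\begin{equation}\label{eq:Y}
\zeta_1^2+\zeta_2^2+\theta(s^2+t^2)=1,\qquad w_1^2=F_1(\theta s),\qquad w_2^2=F_2(\theta t).
\end{equation}
It is finite and flat over the smooth hypersurface $Y_0\subset\A^5$ given by the first equation. Set $f=\theta s$, $g=\theta t$, $q=f^2+g^2$ and $z_i=\theta\zeta_i$. The dense open set $\{\theta\neq0\}$ of $Y$ is then an open subset of the family of Ch\^atelet surfaces
\begin{equation}\label{eq:chatelet}
z_1^2+z_2^2=(r^2-3)(r^2-3-q)
\end{equation}
over $C_1\times C_2$. In particular $Y$ is a geometrically integral fourfold.

\subsection{Failure of real density}

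\begin{theorem}\label{thm:chatelet}
The variety $Y$ is smooth at its real points, and $U=\{w_1>0,\ w_2>0\}$ is a connected component of $Y(\R)$. The set $Y(\Q)\cap U$ is Zariski-dense in $Y$, but every point of $Y(\Q)$ has $r^2>3$. Hence Conjecture~\ref{conj:main} fails for the smooth locus of $Y$.
\end{theorem}
\begin{proof}
At real points $w_1w_2\neq0$, so $Y\to Y_0$ is \'etale there, and $U$ is homeomorphic to $Y_0(\R)$. Scaling $(s,t)$ to zero joins any point of $Y_0(\R)$ to the cylinder $\{s=t=0,\ \zeta_1^2+\zeta_2^2=1\}$. So $U$ is connected, and it contains points with $r=0$.

For Zariski density, fix a rational point of $C_1\times C_2$ and put $m=3+q/2$. On setting $z_1=r^2-m-\tfrac12$, equation \eqref{eq:chatelet} becomes
\[
r^2-z_2^2=m+\tfrac14(1+q^2).
\]
This has rational solutions for infinitely many $r$. So infinitely many of the conics \eqref{eq:chatelet}, with $r$ fixed, are smooth and have a rational point. Thus rational points are Zariski-dense in the fiber, and hence in $Y$. Changing the signs of $w_1,w_2$ shows that those lying in $U$ are already Zariski-dense.

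Now take a point of $Y(\Q)$. We have $\theta\neq0$. If $\theta=q$ then $\theta>0$, so assume $\theta\neq q$. By \eqref{eq:chatelet},
\begin{equation}\label{eq:symbols}
(-1,\theta)_p=(-1,\theta-q)_p\quad\text{for every prime }p.
\end{equation}
We claim that this symbol is always $1$. This is clear for $p\equiv1\pmod4$.

Let $p\equiv3\pmod4$, and suppose $v_p(\theta)$ is odd. Then $v_p(\theta)>0$, since $v_p(\theta)=2v_p(r)$ when $v_p(r)<0$. By Proposition~\ref{prop:coprime-explicit}, $v_p(\theta-q)=v_p(q)$ is even. This contradicts \eqref{eq:symbols}.

Let $p=2$. If $r$ is not a $2$-adic unit, then $\theta\in G$. If it is a unit, then $\theta\equiv2\pmod4$, so $\theta-q\in1+4\Z_2$. In both cases one side of \eqref{eq:symbols} equals $1$.

This proves the claim, and Hilbert reciprocity gives $\theta>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It suffices to treat $n=3$, since we may then multiply by $\mathbb{P}^{n-3}$.

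\subsection{A threefold with connected real locus}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
As $\overline{C}_i$ is isogenous to $E_0$ over $\Q$, there are finite \'etale morphisms $\pi_i:E_0\to\overline{C}_i$ over $\Q$. Let $B\subset E_0\times E_0$ be the preimage of $C_1\times C_2$, and write $q$ also for the pullback of $f^2+g^2$ to $B$. Put
\[
V'=V\times_{C_1\times C_2}B .
\]
This is finite \'etale over $V$, hence smooth, and it contains $X^\circ(B,q)$ as a dense open subset. By resolution of singularities, choose a smooth projective variety $X$ containing $V'$ as a dense open subset.

We check the hypotheses of Proposition~\ref{prop:criterion} with $e=5$ and $\Omega=B(\R)$. The group $E_0(\Q)$ is infinite and $E_0(\R)$ is connected, so $B(\Q)$ is dense in $\Omega$. The image $\pi_i(E_0(\R))$ is a whole component of $\overline{C}_i(\R)$, so it contains one of the two sheets of $C_i(\R)$. Hence $q$ has a zero in $\Omega$. Rational points of $V'$ map to rational points of $V$, so they have $\xi>0$ by Proposition~\ref{prop:sign}. We conclude that $X(\Q)$ is Zariski-dense in $X$ and is not dense in $X(\R)$.

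It remains to show that $X(\R)$ is connected. The equations $\xi=\zeta=1$, $s=f$, $t=g$ define a section $B\to V'$, and so a rational map $\sigma:E_0\times E_0\dashrightarrow X$. Since $E_0(\R)\times E_0(\R)$ is connected, Lemma~\ref{lem:one-component} shows that $\sigma(B(\R))$ lies in one component $U$ of $X(\R)$.

The map $V'(\R)\to V(\R)$ is a proper local homeomorphism. So each component of $V'(\R)$ maps onto a component of $V(\R)$. By Lemma~\ref{lem:components} it therefore contains a point with $\xi=\zeta=1$, that is, a point of $\sigma(B(\R))$. Thus $V'(\R)\subset U$. Since $V'(\R)$ is dense in $X(\R)$, we get $X(\R)=U$.
\end{proof}

\subsection{Number fields with a real place}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $E$ and $S$ be as in \S\ref{subsec:general-curve}. We make three choices, in the following order.
\begin{itemize}
\item By weak approximation, choose $d\in\mathcal{O}_K$ which is negative at the given real place, positive at all other real places, and a square in $K_\p$ for every $\p\in S$. Let $S'$ be the set of primes outside $S$ that divide $d$.
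\item Let $e=2^m$, where $m\geq1$ is divisible by $|k_\p^\times|$ for all $\p\in S'$. Then $e$ is a unit outside $S$, and $e\equiv1\pmod\p$ for $\p\in S'$.
\item Choose the integer $N$ of \S\ref{subsec:general-curve} to be divisible also by $|E(k_\p)|$ for all $\p\in S'$.
\end{itemize}
Let $f,g$ and $B$ be as in \eqref{eq:fg}, and put
\[
q=g^2-df^2,\qquad \Omega=B(\R)\cap\bigl(E(\R)^0\times E(\R)^0\bigr).
\]
The function $q$ is nonconstant, and $q\geq0$ on $\Omega$ because $d<0$. The set $B(K)\cap\Omega$ is dense in $\Omega$ because $E(K)$ is infinite. By Proposition~\ref{prop:coprime-general}, $q$ has a zero in $\Omega$. So, by Proposition~\ref{prop:criterion} and resolution of singularities, it suffices to prove that $\xi>0$ at every point $(b,\xi,\zeta)$ of $X^\circ(B,q)(K)$.

Write $b=(P,Q)$, and write $f,g,q$ for the values at $b$. We show that $(d,\xi)_v=1$ at every place $v$ other than the given real one. This is clear when $d$ is a square in $K_v$, which covers the other archimedean places and the primes in $S$. Two cases remain.

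Case 1: $v=\p\in S'$. Every point of $N\cdot E(K)$ reduces to $O$ modulo $\p$. In particular this holds for $NQ$ and $2NP+R$, so $v_\p(g)<0<v_\p(f)$. As $\p\nmid2$, the element $q=g^2(1-df^2/g^2)$ is a square in $K_\p$ of negative valuation. By Lemma~\ref{lem:local}(2), $\xi$ is a square in $K_\p$, so $(d,\xi)_\p=1$.

Case 2: $v=\p\notin S\cup S'$, and $d$ is not a square in $K_\p$. Then $d$ is a unit whose residue is a non-square. Hence
\[
v_\p(q)=2\min\bigl(v_\p(f),v_\p(g)\bigr),
\]
which is even, and is at most $0$ by Proposition~\ref{prop:coprime-general}. By Lemma~\ref{lem:local}(1), $v_\p(\xi)$ is even. Since $K_\p(\sqrt d)/K_\p$ is unramified, $(d,\xi)_\p=1$.

Hilbert reciprocity now shows that $(d,\xi)_v=1$ at the given real place as well. There $d$ is negative, so $\xi>0$.
\end{proof}

\end{document}
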